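\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{propo}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{exe}[theo]{Example}
\numberwithin{equation}{section}

\newcommand{\id}{\mathrm{id}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\AAA}{\mathcal{A}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\pol}{\mathcal{O}}

\title{Modules of partitions and a free Aldous--Hoover theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We describe all infinite arrays of noncommutative random variables, of any dimension, whose distribution is invariant under quantum permutations of the indices. They are built from a free identically distributed sequence of algebras and an operator-valued free Gaussian family, following a rule given by noncrossing partitions. This is the free counterpart of the Aldous--Hoover theorem, and for matrices it settles the case left open by S. Curran and R. Speicher. The proof treats the spectral spaces of the action as a module over a category of partitions. The same method gives a free counterpart of O. Kallenberg's representation of rotatable arrays.
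\end{abstract}

\maketitle

\section{Introduction}

De Finetti's theorem states that an infinite exchangeable sequence of random variables is conditionally independent and identically distributed. Its extension to arrays was found by D. Aldous \cite{Al81} and D. Hoover \cite{Ho79}. If the law of $(x_{ij})$ is invariant under simultaneous permutations of rows and columns, then it is the law of
\[
\big(f(\xi,\xi_i,\xi_j,\xi_{\{i,j\}})\big)_{i,j}
\]
for a measurable function $f$ and independent uniform variables $\xi,\xi_i,\xi_{\{i,j\}}$. There is a similar formula in every dimension, and O. Kallenberg obtained the corresponding representation for arrays invariant under rotations. Both are proved in \cite[Chapters 7 and 8]{Ka05}.

In free probability, the role of permutations and rotations is played by the quantum groups $S_N^+$ and $O_N^+$ of S. Z. Wang \cite{Wa95,Wa98}. C. K\"ostler and R. Speicher proved in \cite{KS09} that a sequence is invariant under quantum permutations if and only if it is free and identically distributed over its tail algebra. This was extended to sequences of algebras in \cite{Cu09} and to other easy quantum groups in \cite{BCS12}. Arrays were first considered by S. Curran and R. Speicher in \cite{CS11}. They characterized the infinite matrices which are invariant under conjugation by $O_N^+$, or by the hyperoctahedral quantum group $H_N^+$, through an operator-valued $R$-cyclicity condition. The case of $S_N^+$, which is the direct analogue of the Aldous--Hoover setting and involves the weakest of these symmetry assumptions, was left open. To our knowledge it has remained so, and no characterization was known for arrays of dimension three or more.

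We solve this problem in all dimensions. For matrices, the answer is that every quantum exchangeable family is distributed as
\[
x_{ii}=d_i,\qquad x_{ij}=\sum_l a^l_i\,b^l_j+c_{ij}\quad (i\neq j).
\]
Here $d_i,a_i^l,b_i^l$ belong to the $i$-th term of a free identically distributed sequence of algebras, the sum stands for an $L^2$-limit of finite sums, and $(c_{ij})$ is a free Gaussian family over these algebras. Thus the free theory is much more rigid than the classical one: the variable attached to an edge must be Gaussian, and it enters additively.

Our starting point is the approach of A. Freslon, F. Taipe and S. Wang \cite{FTW} to actions of easy quantum groups, which builds on \cite{PR08,Ne14}. They encode an action by its spectral spaces for the tensor powers of the fundamental representation. These spaces form a module over a category of partitions, and they carry a product which is in general not onto. In \cite{FTW} the quantum group is fixed, and such modules serve to construct ergodic actions. We use the idea in the opposite direction, for all $N$ at once. The spectral spaces are then spaces of arrays, and the failure of the product to be onto is measured by what we call primitive arrays. The Gaussian part of the representation consists of exactly these arrays.

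There are two obstacles. The first is that the Gaussianity of primitive arrays is false in the algebra generated by the given variables (Example \ref{ex:hidden}). We repair this by setting aside infinitely many indices as a source of hidden variables, a device borrowed from the classical proofs (see \cite{Al81}). The second is that arbitrary words in the entries have no usable structure. However, moments are combinations of noncrossing partitions, so that it is enough to compute them on words whose pattern of repetitions is noncrossing. On such words, planarity forces primitive arrays to come in pairs.

Section \ref{sec:prelim} fixes notation. In Section \ref{sec:spectral} we introduce the spectral spaces and construct the enlargement. Section \ref{sec:main} contains the representation theorem (Theorem \ref{thm:main}) and its proof, which is given in two parts. Matrices and examples are discussed in Section \ref{sec:examples}, and quantum rotations in Section \ref{sec:rot}. An appendix proves a fact from modular theory which allows us to work with non-tracial states. We do not address uniqueness of the representation, nor separate symmetries of rows and columns.

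\subsection*{Conventions}
A W*-probability space $(M,\varphi)$ is a von Neumann algebra with a faithful normal state, and $\|a\|_2=\varphi(a^*a)^{1/2}$. Conditional expectations are normal and preserve $\varphi$. By Takesaki's theorem \cite{Ta72}, a von Neumann subalgebra admits one if and only if it is invariant under the modular group $(\sigma_t)$. We use freely that two families with the same $*$-distribution generate isomorphic W*-probability spaces.

\section{Preliminaries}\label{sec:prelim}

We collect here the combinatorial and probabilistic notions used in the paper.

\subsection{Words and partitions}

Let $I$ be a countably infinite set of letters. For a word $w\in I^n$, we write $\bar w$ for the reversed word, and $\ker w$ for the partition of the positions according to their letters. The word is \emph{reduced} if neighbouring letters are different. The indicator function of reduced words is
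\[
r(w)=\prod_{a<n}(1-\delta_{w_a,w_{a+1}}).
\]
The symbol $\CC$ denotes either the category $NC$ of noncrossing partitions or the category $NC_2$ of noncrossing pairings. We write $\CC(m,n)$ for its elements with $m$ upper and $n$ lower points, and $\CC(n)=\CC(0,n)$. For $p\in\CC(m,n)$, we put $\delta_p(v,w)=1$ if the letters are constant on each block when $v$ is written on the upper row and $w$ on the lower row, and $\delta_p(v,w)=0$ otherwise. Let $V_n$ be the span of the functions $\delta_\pi$ on $I^n$, for $\pi\in\CC(n)$.

\begin{lem}\label{lem:words}
\begin{enumerate}
\item Let $f=\sum c_\pi\delta_\pi\in V_n$. Then $f(w)$ depends only on $\ker w$. If $\pi$ is minimal among the partitions with $c_\pi\ne0$, then $f(w)=c_\pi$ when $\ker w=\pi$. In particular, $f$ is determined by its values on the words with kernel in $\CC(n)$.
\item Assume that $\ker w$ is noncrossing. If a letter occurs at two positions, then any other letter which occurs between them occurs only between them. Consequently, a segment of $w$ with a repeated letter either is not reduced or contains a letter occurring only once in $w$.
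\end{enumerate}
\end{lem}

\begin{proof}
The first point holds because $\delta_\pi(w)=1$ means $\pi\leq\ker w$. The first assertion of (2) is the definition of noncrossing. For the second one, take a repetition in the segment at minimal distance. If the two positions are not neighbours, any letter between them occurs only once in $w$.
\end{proof}

\subsection{Arrays and their quantum symmetries}

An \emph{array} of dimension $n\geq0$ in $(M,\varphi)$ is a family $x=(x_w)_{w\in I^n}$ of elements of $M$. The adjoint and the product of arrays are defined by
\[
(x^\dagger)_w=(x_{\bar w})^*,\qquad (x\boxtimes y)_{vw}=x_vy_w .
\]

For a finite set $F\subset I$, let $\G_F$ be $S_F^+$ if $\CC=NC$ and $O_F^+$ if $\CC=NC_2$. The Hopf $*$-algebra $\pol(\G_F)$ is universal for self-adjoint generators $(u_{ij})_{i,j\in F}$ forming a unitary matrix, whose entries are moreover projections in the case of $S_F^+$. Its Haar state $h$ is a faithful trace, and we write $L^\infty(\G_F)$ for the von Neumann completion. We put $u_{ij}=\delta_{ij}$ if $i$ or $j$ is not in $F$, and $u_{vw}=u_{v_1w_1}\cdots u_{v_nw_n}$. The extended matrix satisfies the relations of $\G_{F'}$ for every finite $F'\supset F$.

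\begin{defi}
A family $\XX$ of arrays, possibly of different dimensions, is \emph{invariant} if for every product $z$ of elements of $\XX\cup\XX^\dagger$, every finite $F$ and every word $w$ over $F$,
\begin{equation}\label{eq:inv}
\sum_v\varphi(z_v)u_{vw}=\varphi(z_w)1 .
\end{equation}
We say \emph{quantum exchangeable} if $\CC=NC$, and \emph{quantum rotatable} if $\CC=NC_2$.
\end{defi}

For matrices, this is the invariance under conjugation studied in \cite{CS11}. By enlarging $F$, we see that \eqref{eq:inv} then holds for all words over $I$. The intertwiners between tensor powers of $u$ are spanned by the matrices $\delta_p$, $p\in\CC$, restricted to words over $F$ (see \cite{BS09}). Since an element of $V_n$ is determined by its restriction to $F^n$ when $|F|\geq n$, we get the following criterion.

\begin{propo}\label{prop:crit}
The family $\XX$ is invariant if and only if $w\mapsto\varphi(z_w)$ belongs to $V_n$ for every $n$ and every $n$-dimensional product $z$ of elements of $\XX\cup\XX^\dagger$.
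\end{propo}

\subsection{Operator-valued free probability}

We refer to \cite{Sp98,Sh99} for the following. Let $a\mapsto a_i$, $i\in I$, be embeddings of an algebra $A$ which agree on a subalgebra $B$, and assume that $E_B(a_i)=E(a)$ does not depend on $i$. If the images are free over $B$, then
\begin{equation}\label{eq:cum}
E_B(a^1_{i_1}\cdots a^m_{i_m})=\sum_{\pi\in NC(m)}\delta_\pi(i_1\cdots i_m)\,\kappa_\pi(a^1,\dots,a^m),
\end{equation}
where the $\kappa_\pi$ are the $B$-valued free cumulants of $(A,E)$.

Let $\EE:M\to\AAA$ be a conditional expectation. A self-adjoint subset of $M$ is \emph{Gaussian over $\AAA$} if its elements satisfy the Wick formula
\[
\EE(a_0c_1a_1\cdots c_ka_k)=\sum_{\tau\in NC_2(k)}W_\tau,\qquad a_0,\dots,a_k\in\AAA .
\]
Here $W_\tau$ is computed by repeatedly replacing a segment $cac'$, where $a\in\AAA$ and $c,c'$ are paired by $\tau$, with the \emph{covariance} $\EE(cac')$. Equivalently, the real and imaginary parts form an $\AAA$-valued semicircular system.

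\section{The spectral spaces of an invariant family}\label{sec:spectral}

Everything in this section holds for both choices of $\CC$. We first attach a module of partitions to an invariant family, and then enlarge the family so that this module gains an orthogonality property.

\subsection{The module of covariant arrays}

Let $\XX$ be an invariant family whose entries generate $M$. We call $(M,\varphi,\XX)$ a \emph{system}. By \eqref{eq:inv}, the elements $\sum_vx_v\otimes u_{vw}$ have the same $*$-distribution under $\varphi\otimes h$ as the elements $x_w$ under $\varphi$. Hence there is a normal $*$-homomorphism $\alpha_F:M\to M\bar\otimes L^\infty(\G_F)$ with $(\varphi\otimes\id)\alpha_F=\varphi(\cdot)1$ and
\begin{equation}\label{eq:cov}
\alpha_F(x_w)=\sum_vx_v\otimes u_{vw}
\end{equation}
for all $x\in\XX$.

\begin{defi}
An array $x$ in $M$ is \emph{covariant} if \eqref{eq:cov} holds for all $F$ and $w$. We denote by $K_n$ the space of covariant arrays of dimension $n$, and put $B=K_0$.
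\end{defi}

Thus $K_n$ is the spectral space of the $n$-th tensor power of $u$, as in \cite{FTW}, taken for all $F$ simultaneously. The following properties are immediate.

\begin{itemize}
\item Covariant arrays are stable under $\boxtimes$, $\dagger$, and entrywise weak* or $\|\cdot\|_2$-limits in $M$. Their entries span a weak*-dense $*$-subalgebra.
\item Covariant arrays form an invariant family. In particular their joint moments depend only on kernels, and each of them has uniformly bounded entries.
\item If $p\in\CC(m,n)$ has no block contained in the upper row, then
\[
(T_px)_w=\sum_v\delta_p(v,w)x_v
\]
defines a map $T_p:K_m\to K_n$. Indeed, the sum has at most one non-zero term, and $\delta_p$ is an intertwiner.
\end{itemize}

We also need the following fact, whose proof is in Appendix \ref{app}.

\begin{lem}\label{lem:modular}
We have $\alpha_F\sigma_t=(\sigma_t\otimes\id)\alpha_F$. If $N\subset M$ is a von Neumann subalgebra with a conditional expectation $E_N$ and $\alpha_F(N)\subset N\bar\otimes L^\infty(\G_F)$, then $\alpha_FE_N=(E_N\otimes\id)\alpha_F$.
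\end{lem}

In particular, $\sigma_t$ preserves each $K_n$, and there is a conditional expectation $E_B$ onto $B$. A block contained in the upper row would require a sum over $I$. It acts instead through a limit, as in the tail algebra arguments of \cite{KS09}.

\begin{lem}\label{lem:limit}
Let $z\in K_n$, $w\in I^n$, and let $\Lambda$ be a set of letters of $w$. If the letters of $\Lambda$ are replaced with distinct letters leaving every finite subset of $I$, then $z_w$ converges weak* to an element $\lim_\Lambda z_w$. Moreover:
\begin{enumerate}
\item if $y,y'$ are entries of covariant arrays at words avoiding $\Lambda$, then $\varphi(yz_wy')=\varphi(y(\lim_\Lambda z_w)y')$;
\item if the positions not occupied by $\Lambda$ are allowed to vary, the limits form a covariant array;
\item if $\Lambda$ contains all the letters of $w$, then $\lim_\Lambda z_w=E_B(z_w)$.
\end{enumerate}
\end{lem}

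\begin{proof}
The net is bounded, and its moments against entries of covariant arrays are eventually constant, since they depend only on kernels. This gives the convergence and (1). Point (2) holds because $u_{st}=\delta_{st}$ when $t\notin F$. In (3), the limit lies in $B$ by (2), and it is $E_B(z_w)$ by (1).
\end{proof}

\subsection{Primitive arrays and saturation}

Let $M_n$ be the von Neumann algebra generated by the entries of $K_0,\dots,K_n$. By Lemma \ref{lem:modular}, there is a conditional expectation $\EE_n$ onto $M_n$, and applying it entrywise preserves covariance.

\begin{defi}
An array $x\in K_n$, $n\geq1$, is \emph{primitive} if $\EE_{n-1}(x_w)=0$ for all $w$. We denote by $P_n$ the space of such arrays.
\end{defi}

The space $P_n$ is stable under $\dagger$. Since $x-\EE_{n-1}x\in P_n$ for every $x\in K_n$, the algebra $M_n$ is generated by $M_{n-1}$ and the entries of $P_n$. If $x$ is primitive, then any array of smaller dimension whose entries are entries of $x$, or weak* limits of them, is zero as soon as it is covariant. Indeed, its entries lie both in $M_{n-1}$ and in $\ker\EE_{n-1}$.

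\begin{defi}
A system is \emph{saturated} if the following holds. Let $x\in P_n$ and $w\in I^n$. Let $g^1,\dots,g^k$ be covariant arrays, evaluated at words $w^1,\dots,w^k$, each of which has at most $n-1$ positions occupied by letters of $w$. Then, for every $l$,
\begin{equation}\label{eq:sat}
\varphi\big(g^1_{w^1}\cdots g^l_{w^l}\;x_w\;g^{l+1}_{w^{l+1}}\cdots g^k_{w^k}\big)=0 .
\end{equation}
\end{defi}

The point is that the arrays $g^s$ may have large dimension, and may share other letters with each other.

\begin{theo}\label{thm:sat}
Every invariant family has the same $*$-distribution as a family of covariant arrays in a saturated system.
\end{theo}

\begin{proof}
We may assume that the family generates $M$. Relabel its set of letters as
\[
\Omega=I\sqcup J_1\sqcup J_2\sqcup\cdots,
\]
with all pieces countably infinite, and let $K^\Omega$ be its covariant arrays. If we fill some positions of such an array with fixed letters of $\Omega\setminus I$, the other positions form an array over $I$ which is covariant for all $F\subset I$. We call this \emph{freezing}. The frozen arrays generate $M$, so they define a system over $I$, whose actions are the $\alpha_F$ for $F\subset I$. Its covariant arrays include the restriction to $I$ of the given family, which has the original $*$-distribution. We will show that this system is saturated. From now on, $K_n$, $M_n$ and $P_n$ refer to it.

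Put $\Omega_s=I\cup J_1\cup\dots\cup J_s$, and let $N_s$ be generated by the entries of $K^\Omega$ at words over $\Omega_s$. By Lemma \ref{lem:modular}, there is a conditional expectation $\FF_s$ onto $N_s$, and it preserves each $K_n$. Moreover $\FF_s\to\id$ pointwise weak*. As moments depend only on kernels, an injection between sets of letters induces a state-preserving embedding between the corresponding algebras.

\emph{Step 1: $\FF_s$ preserves $P_n$.} Let $\theta_k$ be the endomorphism of $M$ induced by an injection of $\Omega$ which fixes $\Omega_s$ and sends $J_q$ into $J_{q+k}$ for $q>s$. It commutes with $\alpha_F$ for $F\subset I$, so that $\theta_k(M_{n-1})\subset M_{n-1}$.

Let $a$ be an entry of $K^\Omega$. By Lemma \ref{lem:limit}, $\theta_k(a)$ has a weak* limit, which can also be computed by sending the letters outside $\Omega_s$ to infinity inside $I$. This limit therefore lies in $N_s$. It equals $\FF_s(a)$ because $\theta_k$ preserves $\varphi$ and fixes $N_s$. As the $\theta_k$ are isometric for $\|\cdot\|_2$, we get $\theta_k\to\FF_s$ pointwise weak* on $M$. Hence $\FF_s(M_{n-1})\subset M_{n-1}$. The orthogonal projections $\FF_s$ and $\EE_{n-1}$ therefore commute, which proves the claim.

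\emph{Step 2: if $g\in K_m$ has entries in $N_s$, then it extends to an array over $I'=I\cup J_{s+1}$ which is covariant for all $F\subset I'$.} Choose a bijection $\beta:\Omega_s\to\Omega_{s+1}$ which fixes $\Omega_s\setminus I$ and maps $I$ onto $I'$. It induces an isomorphism $\beta:N_s\to N_{s+1}$, which intertwines $\alpha_F$ and $\alpha_{\beta(F)}$ for $F\subset I$. Thus $\tilde g_{\beta(w)}=\beta(g_w)$ defines a covariant array over $I'$.

Let $w\in I^m$, $z\in K^\Omega$, and let $v$ be a word over $\Omega_s$. Then
\[
\varphi(z_v\tilde g_w)=\varphi(z_{\beta^{-1}(v)}\,g_{\beta^{-1}(w)})=\varphi(z_vg_w).
\]
The second equality holds because $\beta^{-1}$ maps $I$ injectively into $I$, and the joint moments of $g$ and a frozen array depend only on kernels. Hence $\FF_s(\tilde g_w)=g_w$. Since also $\|\tilde g_w\|_2=\|g_{\beta^{-1}(w)}\|_2=\|g_w\|_2$, we have $\tilde g_w=g_w$.

\emph{Step 3: proof of \eqref{eq:sat}.} The moment is separately weak*-continuous in each factor. By Step 1, we may thus assume that $x$ and all the $g^q$ have entries in some $N_s$. Extend them to $I'$ by Step 2. The extended arrays form an invariant family over $I'$. Consequently, the moment does not change if the letters which do not occur in $w$ are replaced with distinct letters of $J_{s+1}$.

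After this replacement, each factor other than $x_w$ is an entry of a frozen array of dimension at most $n-1$, so it lies in $M_{n-1}$. The moment is then $\varphi(yx_wy')$ with $y,y'\in M_{n-1}$, and this equals $\varphi(y\,\EE_{n-1}(x_w)\,y')=0$.
\end{proof}

\section{The representation theorem for quantum exchangeable arrays}\label{sec:main}

In this section $\CC=NC$. We state the theorem, prove that its condition is sufficient, and then recover the representation from the spectral spaces.

\subsection{The statement}

It may help to keep the classical formula in mind. The variable $\xi$ becomes an algebra $B$, and the variables $\xi_i$ become copies $A_i$ of an algebra $A\supset B$ which are free over $B$. The variables attached to larger sets of indices become Gaussian elements attached to reduced words. Such an element interacts on the left only with the algebra of its first letter, and on the right only with that of its last letter.

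\begin{defi}\label{def:standard}
A \emph{standard structure} on $(M,\varphi)$ consists of the following data, which together must generate $M$.
\begin{enumerate}[label=(S\arabic*)]
\item\label{S1} Von Neumann algebras $B\subset A$ and normal unital embeddings $a\mapsto a_i$ of $A$ into $M$, $i\in I$, which agree on $B$. There are conditional expectations $E_B$, $E_i$ and $\EE$ onto $B$, onto the image $A_i$, and onto $\AAA=\bigvee_iA_i$. The element $E(a)=E_B(a_i)$ does not depend on $i$, and the $A_i$ are free over $B$.
\item\label{S2} For each $n\geq2$, a set $P_n$ of $n$-dimensional arrays which is stable under $\dagger$. All their entries together form a Gaussian family over $\AAA$, with covariance
\begin{equation}\label{eq:covariance}
\EE(x_w\,a\,y_v)=r(w)\,\delta_{v,\bar w}\;\eta_{x,y}\big(E_{w_n}(a)\big)_{w_1},\qquad x\in P_n,\ a\in\AAA,
\end{equation}
for some linear maps $\eta_{x,y}:A\to A$. Here $A_{w_n}$ is identified with $A$.
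\end{enumerate}
\end{defi}

By \eqref{eq:covariance}, the arrays of $P_n$ vanish on non-reduced words. We regard the elements of $B$ and $A$ as arrays of dimension $0$ and $1$.

We now say which functions of these data are allowed. Following \cite{FW16}, call $p\in NC(m,n)$ a \emph{building partition} if the upper points lie in distinct blocks, each of which meets the lower row. Such partitions are stable under composition.

\begin{defi}
A \emph{monomial} of dimension $m$ is an array
\[
\mu_v=g^1_{v|S_1}\cdots g^k_{v|S_k},\qquad v\in I^m .
\]
Here $S_1,\dots,S_k$ are intervals of $\{1,\dots,m\}$ such that $s\leq s'$ whenever $s\in S_l$, $s'\in S_{l'}$ and $l<l'$. The factor $g^l$ belongs to $B$, $A$ or $P_{|S_l|}$, according as $S_l$ has zero, one or more points. An \emph{elementary array} is a linear combination of arrays $T_p\mu$, where $\mu$ is a monomial and $p$ is a building partition.
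\end{defi}

For instance, if $a\in A$ and $c,c'\in P_2$, then $c_{ij}a_jc'_{jk}$, $c_{ik}$ and $\delta_{ik}a_i$ are elementary arrays in $(i,j,k)$.

\begin{theo}\label{thm:main}
Let $\XX$ be a family of arrays of arbitrary dimensions in a W*-probability space. The following are equivalent:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\XX$ is quantum exchangeable;
\item $\XX$ has the same $*$-distribution as a family of arrays in a W*-probability space with a standard structure, each of which is an entrywise $\|\cdot\|_2$-limit of elementary arrays.
\end{enumerate}
\end{theo}

\subsection{From standard structures to quantum symmetry}

Assume \ref{S1}, and let sets $P_n$ and linear maps $\eta_{x,y}$ be given. Consider a product $g^1_{w^1}\cdots g^k_{w^k}$ with each $g^l$ in $A$ or in some $P_n$. Its \emph{Wick expression} is the number obtained by applying $\varphi$ to the right-hand side of the Wick formula, with the right-hand side of \eqref{eq:covariance} as covariance. It is defined whether or not \ref{S2} holds.

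\begin{lem}\label{lem:wick}
As a function of the word $w^1\cdots w^k$, the Wick expression is a linear combination of the functions $\delta_\pi$ with $\pi$ noncrossing.
\end{lem}

\begin{proof}
Let $b,a^1,\dots,a^m\in A$. The cumulant $\kappa_\pi(b,a^1,\dots,a^m)$ is a linear combination of nested moments. It is therefore equal to $E(ba^\pi)$ for some $a^\pi\in A$ which does not depend on $b$. Applying \eqref{eq:cum} to $b_ja^1_{i_1}\cdots a^m_{i_m}$ for all $b$, we obtain
\[
E_j(a^1_{i_1}\cdots a^m_{i_m})=\sum_{\pi\in NC(m+1)}\delta_\pi(j\,i_1\cdots i_m)\,(a^\pi)_j .
\]

We treat the term of each pairing $\tau$ separately, by induction on the number of pairs. If there is none, the claim follows from \eqref{eq:cum}. Otherwise, some pair of $\tau$ bounds a segment $x_wa^1_{i_1}\cdots a^m_{i_m}y_v$, which is to be replaced with
\[
\sum_{\pi}r(w)\,\delta_{v,\bar w}\,\delta_\pi(w_ni_1\cdots i_m)\;\eta_{x,y}(a^\pi)_{w_1}.
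\]
Expand $r(w)$. Each scalar coefficient becomes a linear combination of functions $\delta_\rho(w\,i_1\cdots i_m\,v)$, where $\rho$ is noncrossing and joins the first point to the last one. The induction hypothesis applies to the shorter product, in which the segment has become the single letter $w_1$. Substituting such a $\rho$ for one point of a noncrossing partition gives a noncrossing partition, and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}, first part]
Assume (ii). By Lemma \ref{lem:wick} and Proposition \ref{prop:crit}, the arrays of $A$ and of the $P_n$ form a quantum exchangeable family. It generates $M$, so it defines a system. The elements of $B$ are covariant because $\sum_iu_{ij}=1$.

A monomial equals $T_q(g^1\boxtimes\cdots\boxtimes g^k)$, where $q$ joins each upper point to the lower point prescribed by the intervals. This partition is noncrossing, so monomials are covariant. Hence elementary arrays and their limits are covariant, and they form a quantum exchangeable family.
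\end{proof}

\subsection{Decomposition of the spectral spaces}

We now fix a system. Define $L_a,D_a:K_n\to K_{n-1}$ as follows. The map $L_a$ sends the letter at position $a$ to infinity, as in Lemma \ref{lem:limit}. The map $D_a$ restricts an array to the words with $w_a=w_{a+1}$, and it is of the form $T_p$.

Call $x\in K_n$ \emph{pure} if it vanishes on non-reduced words and $L_ax=0$ for all $a$. Elements of $B$ are pure, and so are primitive arrays. The next two lemmas are a version, for infinitely many letters, of the decomposition of tensor powers of $u$ in \cite{FW16}.

\begin{lem}\label{lem:orth}
Let $x\in K_n$ and $y\in K_m$ be pure. Then $\varphi(x_v^*y_w)=0$ unless $v=w$. If $n=m$, then $\varphi(x_w^*y_w)$ is the same for all reduced words $w$.
\end{lem}

\begin{proof}
Write $\varphi(x_v^*y_w)=\sum c_\pi\delta_\pi(\bar vw)$, and let $\pi$ be minimal with $c_\pi\neq0$. By Lemma \ref{lem:words}(1), the moment is non-zero when $\ker(\bar vw)=\pi$. Then $v$ and $w$ are reduced, and no letter occurs only once in $\bar vw$, by Lemma \ref{lem:limit}(1). By Lemma \ref{lem:words}(2), no letter is repeated within $v$ or within $w$. Hence $n=m$ and $\pi$ is the nested pairing $\rho$.

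It follows that every partition with a non-zero coefficient is at least $\rho$. A noncrossing partition strictly above $\rho$ joins two neighbouring pairs of $\rho$, so its function vanishes when $w$ is reduced. For reduced $v$ and $w$, the moment is therefore $c_\rho\delta_{v,w}$.
\end{proof}

\begin{lem}\label{lem:decomp}
Every $x\in K_n$ is a finite sum of arrays $T_py$, with $p$ a building partition and $y$ pure. The arrays $y$ can be obtained from $x$ by linear combinations and by applying the maps $L_a$, $D_a$ and $T_q$ with $q$ building.
\end{lem}

\begin{proof}
Let $e_a$ be the map $L_a$ followed by the insertion of a dummy index at position $a$, and put $(d_ax)_w=\delta_{w_a,w_{a+1}}x_w$. Then $e_a=T_qL_a$ and $d_a=T_{q'}D_a$ for building partitions $q$ and $q'$. The $e_a$ commute, since both iterated limits have the same moments, and $L_ae_a=L_a$. Set
\[
x^0=\prod_{a<n}(1-d_a)\prod_{a\leq n}(1-e_a)\,x .
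\]
The first product is the multiplication by $r$. When one letter goes to infinity, the factors of $r$ which involve it become $1$, and the others do not change. Thus $x^0$ is pure. Expanding the products shows that $x-x^0$ is a sum of arrays $T_qx'$, with $q$ building and $x'\in K_{n-1}$. We conclude by induction on $n$.
\end{proof}

Put $A=K_1$. It is a $*$-algebra for the entrywise operations, and it contains $B$ as the constant arrays. Each map $a\mapsto a_i$ is isometric. Its image $A_i$ is a von Neumann algebra, because the unit ball of $A$ is compact for entrywise weak* convergence. By Lemma \ref{lem:modular}, $A_i$ admits a conditional expectation $E_i$. Note that $\AAA=M_1$ and $\EE=\EE_1$. The freeness in the next lemma is the argument of \cite{KS09,Cu09}, carried out over $B$.

\begin{lem}\label{lem:vertex}
These data satisfy \ref{S1}. Moreover, if $z$ is covariant and $\Lambda$ is the set of letters of $w$ other than $j$, then $\lim_\Lambda z_w=E_j(z_w)$.
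\end{lem}

\begin{proof}
By Lemma \ref{lem:limit}(3), $E_B(a_i)=L_1a$ does not depend on $i$. If $a^1,\dots,a^m\in\ker E$ with $m\geq 1$, then the array $r(w)a^1_{w_1}\cdots a^m_{w_m}$ is pure. Its entries are orthogonal to $B$ by Lemma \ref{lem:orth}, which is freeness over $B$.

For the last assertion, we may assume that $j$ occurs in $w$. By Lemma \ref{lem:limit}(2), followed by the restriction to constant words, $\lim_\Lambda z_w$ is the $j$-th entry of an element of $K_1$. By Lemma \ref{lem:limit}(1), it has the same inner products with $A_j$ as $z_w$.
\end{proof}

\subsection{From quantum symmetry to standard structures}

The following proposition is the heart of the proof.

\begin{propo}\label{prop:gauss}
In a saturated system, $B$, $A=K_1$ and the spaces $P_n$ of primitive arrays, $n\geq2$, form a standard structure.
\end{propo}

\begin{proof}
These data generate $M$, and \ref{S1} is Lemma \ref{lem:vertex}. For $x,y\in P_n$ and $a\in A$, set
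\[
\eta_{x,y}(a)_{w_1}=E_{w_1}(x_w\,a_{w_n}\,y_{\bar w}),
\]
where $w$ has distinct letters. By Lemma \ref{lem:vertex}, this defines an element $\eta_{x,y}(a)$ of $A$ which does not depend on $w$, and $\eta_{x,y}$ is normal.

We claim that each moment $\varphi(g^1_{w^1}\cdots g^k_{w^k})$, with factors in $A$ or in the $P_n$, equals its Wick expression. This implies \ref{S2}, because products of elements of the $A_i$ span a weak*-dense subalgebra of $\AAA$. By Lemma \ref{lem:wick}, both sides of the claim belong to the same space $V_m$. By Lemma \ref{lem:words}(1), we may therefore assume that $\ker(w^1\cdots w^k)$ is noncrossing. We argue by induction on the number of primitive factors. If there is none, there is nothing to prove.

\emph{Repeated letters.} Suppose that a primitive factor $x_w$ has a repeated letter. By Lemma \ref{lem:words}(2), either $w$ is not reduced, or one of its letters occurs only once in the whole product. The moment vanishes in both cases, since $x$ is pure. So does the Wick expression, since either $r(w)=0$ or no other factor has the word $\bar w$. We can thus assume that the letters of each factor are distinct.

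\emph{Pairing of the factors.} If two different letters occur together in two factors, then they occur in opposite orders, for otherwise there would be a crossing. In particular, they cannot occur together in three factors.

Suppose that, for some primitive factor $x_w$, no other factor contains all the letters of $w$. Then the moment vanishes by \eqref{eq:sat}, and the Wick expression vanishes as before.

In the remaining case, the letters of each primitive factor $x$ are contained in those of another factor $x'$. This factor is primitive, since it has at least two letters. Its letters are in turn contained in those of a factor $x''\neq x'$. Two letters of $x$ now occur in $x$, $x'$ and $x''$, so that $x''=x$. Hence the words of $x$ and $x'$ are the reverse of each other, and $x'$ is unique. This defines a pairing $\tau$ of the primitive factors. It is noncrossing, because from two crossing pairs we could choose two different letters which cross. It is the only pairing that can contribute to the Wick expression.

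\emph{Removal of a pair.} Choose a pair of $\tau$ which bounds a segment
\[
x_w\;a^1_{i_1}\cdots a^m_{i_m}\;y_{\bar w}
\]
with $a^1,\dots,a^m\in A$. The letters $i_s\neq w_n$ lie between two occurrences of $w_n$, so they occur only in the middle product. By Lemmas \ref{lem:limit}(1) and \ref{lem:vertex}, we may replace that product with $a_{w_n}=E_{w_n}(a^1_{i_1}\cdots a^m_{i_m})$ without changing the moment.

Similarly, $w_2,\dots,w_n$ lie between two occurrences of $w_1$, so they do not occur outside the segment. We may therefore replace $x_wa_{w_n}y_{\bar w}$ with $\eta_{x,y}(a)_{w_1}$. This is exactly the substitution which defines the term of $\tau$ in the Wick expression. The new word has a noncrossing kernel and two fewer primitive factors, so the induction hypothesis applies.
\end{proof}

It remains to expand an arbitrary covariant array in terms of this structure.

\begin{lem}\label{lem:stable}
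In the setting of Proposition \ref{prop:gauss}, elementary arrays are stable under $D_a$, $L_a$ and the maps $T_q$ with $q$ building.
\end{lem}

\begin{proof}
The case of $T_q$ is clear. Let $\mu$ be a monomial and $p$ a building partition. Below, $p'$ denotes a suitable building partition.

The map $D_a$ merges the lower points $a$ and $a+1$ of $p$. If they are joined to two different upper points, then these are neighbours $s$ and $s+1$, and $D_aT_p\mu=T_{p'}D_s\mu$. The array $D_s\mu$ is zero if some interval $S_l$ contains both $s$ and $s+1$, and it is a monomial otherwise. In all other cases, $D_aT_p\mu=T_{p'}\mu$.

If the block of the lower point $a$ contains another lower point, then $L_aT_p\mu=0$. If it is a singleton, then $L_aT_p\mu=T_{p'}\mu$. Otherwise it consists of $a$ and an upper point $s$, and $L_aT_p\mu=T_{p'}L_s\mu$.

To compute $L_s\mu$, call $t$ the letter at position $s$. The factors of $\mu$ which involve this position are consecutive, up to factors from $B$. Their product has one of the forms
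\[
b_t,\qquad x_{vtv'},\qquad x_{vt}b_t,\qquad b_ty_{tv'},\qquad x_{vt}b_ty_{tv'},
\]
where $b\in A$, the arrays $x,y$ are primitive, and $v,v'$ are non-empty. The first tends to $E(b)\in B$ as $t\to\infty$. For the others, apply the Wick formula to their moments against products which do not involve $t$. A factor containing $t$ can only be paired with another factor containing $t$. The next three limits are therefore zero, and the last one is
\[
r(v)\,\delta_{v',\bar v}\;\eta_{x,y}(b)_{v_1}.
\]
Expanding $r(v)$ shows that $L_s\mu$ is a linear combination of arrays $T_q\mu'$ with $q$ building. Here $\mu'$ is the monomial in which all the positions of $x$ and $y$ are collapsed to a single one, carrying $\eta_{x,y}(b)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}, second part]
Assume (i). By Theorem \ref{thm:sat}, we may assume that $\XX$ consists of covariant arrays in a saturated system. Proposition \ref{prop:gauss} provides a standard structure. We show that every covariant array $x$ is a limit of elementary arrays. By Lemma \ref{lem:decomp}, it is enough to do so when $x$ is pure.

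For a reduced word $v$, let $H_v\subset L^2(M,\varphi)$ be the closure of the set of entries $y_v$, where $y$ is pure and elementary of dimension $|v|$. These subspaces are mutually orthogonal by Lemma \ref{lem:orth}. Their sum is $L^2(M,\varphi)$: the entries of monomials are total, and by Lemmas \ref{lem:decomp} and \ref{lem:stable} each of them is a sum of entries of pure elementary arrays.

Fix a reduced word $w$ whose length is the dimension of $x$. By Lemma \ref{lem:orth}, $x_w$ is orthogonal to $H_v$ for all $v\neq w$, so $x_w\in H_w$. Given $\varepsilon>0$, there is thus a pure elementary array $y$ with $\|x_w-y_w\|_2<\varepsilon$. Since $x-y$ is pure, Lemma \ref{lem:orth} gives the same bound at every word.
\end{proof}

\section{Matrices and examples}\label{sec:examples}

We keep $\CC=NC$, and begin with the answer to the problem left open in \cite{CS11}.

\begin{coro}\label{cor:matrix}
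A family of infinite matrices is quantum exchangeable if and only if it has the same $*$-distribution as a family of matrices in a W*-probability space with a standard structure, each of the form
\[
x_{ii}=d_i,\qquad x_{ij}=f_{ij}+c_{ij}\quad(i\neq j).
\]
Here $d\in A$ and $c\in P_2$, and there is a sequence of finite sums $\sum_la^l\otimes b^l\in A\otimes A$ such that $\sum_la^l_ib^l_j\to f_{ij}$ in $\|\cdot\|_2$ for all $i\neq j$.
\end{coro}

\begin{proof}
Such a matrix is the limit of the elementary arrays $\delta_{ij}d_i+(1-\delta_{ij})\sum_la_i^lb_j^l+c_{ij}$, so the condition is sufficient. Conversely, let $x$ be covariant in a saturated system. Put $d=D_1x$, $f=\EE x$ and $c=x-f\in P_2$. For $i\neq j$, the entry of an elementary array is a sum of terms $a_ib_j$ and $a_ic'_{ij}b_j$ with $c'\in P_2$. The expectation $\EE$ kills the terms of the second kind. Applying it to an approximation of $x$ by elementary arrays therefore gives the required approximation of $f$.
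\end{proof}

\begin{exe}
Standard structures exist in abundance. Let $B\subset A$ be von Neumann algebras with a faithful normal trace $\mathrm{tr}$, and let $\AAA$ be the free product over $B$ of copies of $A$ indexed by $I$. For each $n\geq2$, choose a set $P_n$ with an involution $\dagger$, and normal maps $\eta_{x,y}:A\to A$. Assume that the matrix $(\eta_{x^\dagger,y})_{x,y}$ is completely positive and that
\[
\mathrm{tr}(\eta_{x,y}(a)b)=\mathrm{tr}(a\,\eta_{y,x}(b)).
\]
Then \eqref{eq:covariance} is a completely positive and trace-symmetric covariance on $\AAA$. The Fock space construction of \cite{Sh99} realizes it in a tracial W*-probability space.
\end{exe}

\begin{exe}\label{ex:hidden}
The enlargement of Theorem \ref{thm:sat} cannot be omitted from Proposition \ref{prop:gauss}. Let $(s_i)$ be free standard semicircular variables and put $x_{ij}=s_is_j$. This matrix is quantum exchangeable by Corollary \ref{cor:matrix}. Consider the system generated by $x$ alone.

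By Lemma \ref{lem:vertex} and freeness, $E_j$ maps polynomials in the entries of $x$ to even polynomials in $s_j$. Hence $A_j$ is generated by $s_j^2$. Changing the sign of $s_i$ fixes $\AAA$ pointwise, so $c_{ij}=(1-\delta_{ij})s_is_j$ is primitive. It is not Gaussian over $\AAA$, since
\[
\varphi(c_{12}c_{23}c_{31})=\varphi(s_1s_2^2s_3^2s_1)=1 .
\]
After the enlargement, the elements $s_is_t$ with $t$ frozen belong to $A_i$, and $x_{ij}$ is recovered as the limit of the averages over $t$ of $(s_is_t)(s_ts_j)$.
\end{exe}

Finally, the spectral spaces show that classical random arrays have no interesting quantum symmetry. As in the rigidity theorem of \cite{FTW}, the reason is that commutativity would force a component of the product to be symmetric.

\begin{propo}
If a quantum exchangeable family generates a commutative von Neumann algebra, then each of its arrays has the form $x_w=\sum_{\pi\in NC(n)}\delta_\pi(w)b_\pi$ with $b_\pi\in B$.
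\end{propo}

\begin{proof}
By Lemma \ref{lem:decomp}, it is enough to show that a pure array $x$ of positive dimension is zero. The array $y=r\cdot(x\boxtimes x)$ is pure. Let $v$ and $w$ be reduced words with no common letter. Then $y_{vw}=x_vx_w=y_{wv}$ by commutativity, while $y_{vw}$ and $y_{wv}$ are orthogonal by Lemma \ref{lem:orth}. Thus $x_vx_w=0$.

Now take $v$ and $w$ with the same kernel, and put $b=E_B(x_v^*x_v)=E_B(x_w^*x_w)$. Lemma \ref{lem:limit} gives $\varphi(b^2)=\varphi(x_v^*x_vx_w^*x_w)=0$. Hence $x_v=0$.
\end{proof}

\section{Quantum rotatable arrays}\label{sec:rot}

We now take $\CC=NC_2$. For matrices, quantum rotatability was characterized in \cite{CS11} in terms of cumulants. Section \ref{sec:spectral} yields an explicit representation, valid in all dimensions.

\begin{theo}\label{thm:rot}
A family of arrays is quantum rotatable if and only if it has the same $*$-distribution as a family in a W*-probability space $(M,\varphi)$ with the following properties.
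\begin{enumerate}
\item $M$ is generated by a subalgebra $B$, which admits a conditional expectation $E_B$, and by the entries of $\dagger$-stable sets $P_n$ of $n$-dimensional arrays, $n\geq1$. These entries form a Gaussian family over $B$, with covariance
\[
E_B(x_w\,b\,y_v)=\delta_{v,\bar w}\,\eta_{x,y}(b).
\]
\item Each array of the family is an entrywise $\|\cdot\|_2$-limit of linear combinations of arrays $T_p(g^1\boxtimes\cdots\boxtimes g^k)$. Here each $g^l$ lies in $B$ or in some $P_n$, and $p\in NC_2$ has no pair in its upper row.
\end{enumerate}
\end{theo}

\begin{proof}
We call elementary the linear combinations appearing in (2). For the covariance in (1), each term of a Wick expression is a constant multiple of $\delta_\pi$ for a noncrossing pairing $\pi$. If (1) holds, then $B$ and the $P_n$ therefore form a quantum rotatable family. Elementary arrays and their limits are covariant for it, so the condition is sufficient.

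Conversely, by Theorem \ref{thm:sat} we may work in a saturated system. Let $B=K_0$, and let $P_n$ be the space of primitive arrays. Define $C_a:K_n\to K_{n-2}$ by putting one letter at both positions $a$ and $a+1$, and sending it to infinity. The maps $C_a$ vanish on primitive arrays.

\emph{Proof of (1).} Put $\eta_{x,y}(b)=E_B(x_wby_{\bar w})$ for any $w$ with distinct letters. By Lemma \ref{lem:words}(1), it is enough to compare moments and Wick expressions on words whose kernel is a noncrossing pairing.

If a primitive factor has a repeated letter, then it has two equal neighbouring letters, and that letter occurs nowhere else. The moment vanishes by Lemma \ref{lem:limit}(1), and the Wick expression vanishes because the factor has no partner. Assume next that no factor has a repeated letter. By \eqref{eq:sat}, both sides vanish unless the letters of each primitive factor are all contained in another factor. In that case, as each letter occurs exactly twice, the primitive factors are matched by a unique noncrossing pairing, and matched factors have reversed words. An innermost pair bounds a segment $x_wby_{\bar w}$ whose letters occur nowhere else. By Lemma \ref{lem:limit}, it can be replaced with $\eta_{x,y}(b)$, and we conclude by induction.

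\emph{Proof of (2).} Call $x\in K_n$ pure if $C_ax=0$ for all $a$. Let $x,y$ be pure, and write $\varphi(x_v^*y_w)=\sum c_\pi\delta_\pi(\bar vw)$. The coefficient $c_\pi$ is the value of this moment at a word with kernel $\pi$. It vanishes if $\pi$ has a pair within $v$ or within $w$, for $\pi$ then has such a pair made of neighbours. Hence $\varphi(x_v^*y_w)$ is a constant multiple of $\delta_{v,w}$.

Let $\iota_a:K_{n-2}\to K_n$ insert the factor $\delta_{w_a,w_{a+1}}$, and put $e_a=\iota_aC_a$. We have $C_a\iota_a=\id$ and $C_a\iota_{a\pm1}=0$, while $e_a$ and $e_{a'}$ commute for $|a-a'|\geq2$. The $e_a$ are thus commuting idempotents, and $\prod_a(1-e_a)x$ is pure. By induction on the dimension, every covariant array is a sum of arrays $T_py$ with $p$ as in (2) and $y$ pure. The arrays $y$ are obtained from the given one by linear combinations and the maps $C_a$ and $\iota_a$.

These maps preserve elementary arrays. This is clear for $\iota_a$. Consider $C_aT_p\mu$, where $\mu=g^1\boxtimes\cdots\boxtimes g^k$. If the lower points $a$ and $a+1$ form a pair of $p$, this pair is removed. If one of them is paired with some other lower point, the result is zero. Otherwise they are joined to neighbouring upper points $s$ and $s+1$, and we obtain $T_{p'}C_s\mu$. The array $C_s\mu$ is zero if both positions lie in the same factor. If not, the Wick formula shows that $x_{vt}by_{tv'}$ tends to $\delta_{v',\bar v}\,\eta_{x,y}(b)$ as $t\to\infty$, so that $C_s\mu$ is elementary.

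It follows that $L^2(M,\varphi)$ is the orthogonal sum, over all words $v$, of the closures $H_v$ of the sets of entries $y_v$ of pure elementary arrays. If $x$ is pure, then $x_w$ is orthogonal to $H_v$ for $v\ne w$, so it lies in $H_w$. An approximation of $x_w$ by $y_w$ is equally good at every word, because $x-y$ is pure. This proves (2) for pure arrays, and hence for all covariant arrays.
\end{proof}

\appendix

\section{Proof of Lemma \ref{lem:modular}}\label{app}

The lemma is a known consequence of $\G_F$ being of Kac type. We give the short argument, which is the one used in \cite{AC82} for maps admitting an adjoint.

Let $S$ be the antipode of $\pol(\G_F)$. It is involutive, it commutes with $*$, it preserves $h$, and $S(u_{vw})=u_{wv}^*$. For $c=c^*\in\pol(\G_F)$, put
\[
\Phi_c=(\id\otimes h(c\,\cdot))\,\alpha_F .
\]
This is a normal $*$-preserving map on $M$. By the Cauchy--Schwarz inequality, it extends to a bounded operator $U_c$ on $L^2(M,\varphi)$.

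Let $x$ and $y$ be products of elements of $\XX\cup\XX^\dagger$. Equation \eqref{eq:inv} for $x\boxtimes y$ and the unitarity of the tensor powers of $u$ give
\[
\sum_v\varphi(x_vy_{w'})\,u_{vw}=\sum_{v'}\varphi(x_wy_{v'})\,S(u_{v'w'}).
\]
Apply $h(c\,\cdot)$, and use $h(cS(d))=h(S(c)d)$. We obtain $\varphi(\Phi_c(a)b)=\varphi(a\Phi_{S(c)}(b))$ for $a=x_w$ and $b=y_{w'}$, and hence for all $a,b\in M$. Therefore $U_c^*=U_{S(c)}$.

Both $U_c$ and $U_c^*$ come from $*$-preserving maps, so they commute with the Tomita operator. It follows that $U_c$ commutes with the modular operator, that is, $\Phi_c\sigma_t=\sigma_t\Phi_c$. If $N$ is as in the lemma, then $U_c$ and $U_c^*$ both preserve $L^2(N,\varphi)$, so that $\Phi_cE_N=E_N\Phi_c$. The functionals $h(c\,\cdot)$ separate the points of $L^\infty(\G_F)$, and both assertions follow. \qed

\end{document}
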